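\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HR}{\mathbb{H}^2\times\mathbb{R}}
\newcommand{\SLt}{\widetilde{\mathrm{SL}}_2}

\begin{document}
\title{Elementary equivalence of $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the first-order theory of the fundamental group distinguishes closed orientable aspherical $3$-manifolds, except in the geometry $\HR$. We describe the exceptions up to one family of circle bundles, and we treat connected sums.
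\end{abstract}

\section{Introduction}

The solution of Tarski's problem by Sela \cite{Se6} and by Kharlampovich and Myasnikov \cite{KM} shows that first-order logic does not see the rank of a non abelian free group, nor the genus of a closed orientable hyperbolic surface. Sela then classified torsion-free hyperbolic groups up to elementary equivalence \cite{Se7} (see also \cite{GLS}), and his methods were used to decide which of them are homogeneous \cite{PS,OH,DBP}.

Two groups are elementarily equivalent, written $G\equiv H$, if they satisfy the same first-order sentences in the language of groups. A countable group is homogeneous if any two finite tuples which satisfy the same formulas differ by an automorphism.

This paper is about Tarski's problem in dimension three: which $3$-manifolds have elementarily equivalent fundamental groups? Unless otherwise stated, $3$-manifolds are closed, connected and orientable. Call an aspherical $3$-manifold $M$ \emph{rigid} if every aspherical $3$-manifold $N$ with $\pi_1N\equiv\pi_1M$ is homeomorphic to $M$. We prove that \emph{every aspherical $3$-manifold which is not modelled on $\HR$ is rigid}.

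Hyperbolic manifolds were distinguished from one another by Sela \cite{Se7}, and the virtually solvable case follows from work of Oger \cite{Og88} and Lasserre \cite{La}. We know of no earlier answer for non geometric manifolds or for the geometry $\SLt$. The analogous statement for profinite completions is false, both for Sol manifolds \cite{Fu} and for graph manifolds \cite{Wi}.

Here are three ways in which first-order logic can fail to recognise a manifold.

\begin{ex}
If $M$ is hyperbolic then $\pi_1M\equiv\pi_1M*\Z$ by \cite{Se7}. So the theory does not distinguish $M$ from $M\#(S^1\times S^2)$.
\end{ex}

\begin{ex}
Consider the Seifert manifolds with groups
$$\langle q_1,q_2,q_3,z \mid z \text{ central},\ q_i^7=z^{\beta_i},\ q_1q_2q_3=z\rangle$$
for $\beta=(1,1,5)$ and $\beta=(2,2,3)$. They have Euler number zero and are not homeomorphic. The second triple is twice the first modulo $7$, and this rescaling can be realised by an automorphism of an ultrapower of $\langle z\rangle$. Hence the groups are elementarily equivalent. Pairs of this kind were studied by Hempel \cite{He}.
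\end{ex}

\begin{ex}
Elementary equivalence is preserved by direct products. So the manifolds $\Sigma\times S^1$, with $\Sigma$ of genus at least $2$, all have elementarily equivalent groups.
\end{ex}

Our main results, Theorems \ref{MainAspherical} and \ref{MainGeneral}, say that nothing else can happen, provided the last example is allowed to include twisted products over non orientable surfaces of even genus. We also show that the group of a non geometric irreducible manifold is homogeneous, and is a prime model of its theory (Theorem \ref{MainHomogeneous}).

Two points are not decided here. One is whether the twisted products just mentioned really are equivalent to one another. The other is whether a non geometric irreducible manifold can be distinguished from its connected sums with copies of $S^1\times S^2$.

The strategy is that of Dente-Byron and Perin \cite[Section 3]{DBP}, which refines arguments from \cite{Se7,PS}. To compare two tuples of a hyperbolic group, they produce morphisms in both directions between the associated cores which are injective on each free factor and keep different factors apart, and conclude by a co-Hopf property. They obtain such morphisms from a first-order formula by showing that any other morphism can be twisted so as to kill one of finitely many elements. We do the same for the geometric decomposition of a $3$-manifold. A Seifert piece has a centre up to index two, and we cannot ask for injectivity on it. We only prescribe where its fibre goes, and show that this is enough to force the degree to be non zero. A theorem of Wang on self-maps then replaces the co-Hopf property.

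\section{Decompositions and degree}

We use geometrisation throughout. The standard facts recalled in this section can be found in \cite{AFW,Sc}.

\subsection{Prime decomposition}

Let $N$ be a $3$-manifold. Then $G=\pi_1N$ splits as $G_1*\dots*G_k*F$, where $F$ is free and the $G_i$ are the groups of the \emph{irreducible summands} $N_i\neq S^3$ of $N$. We call the conjugates of the $G_i$ the \emph{factors} of $G$. The group $G$ acts on a tree with trivial edge stabilisers whose non trivial vertex stabilisers are the factors. In particular the factors are malnormal, distinct factors intersect trivially, and a non trivial element which lies in no factor has cyclic centraliser.

\begin{defi}
An irreducible $3$-manifold, or its group, is \emph{of the first kind} if the manifold is hyperbolic or non geometric. It is \emph{of the second kind} otherwise, that is, if the manifold is Seifert fibred or modelled on Sol.
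\end{defi}

An irreducible manifold with infinite group is aspherical, and is determined up to homeomorphism by its group. This group is torsion-free and residually finite, hence Hopfian. In the Seifert case it has an infinite cyclic normal subgroup. In the Sol case it has a normal subgroup $\Z^2$ with quotient $\Z$ or $\Z/2*\Z/2$.

\subsection{Geometric decomposition}

Suppose $N$ is of the first kind. It contains a minimal family of disjoint incompressible tori and Klein bottles, empty if and only if $N$ is hyperbolic, whose complementary pieces are either hyperbolic of finite volume or Seifert fibred over a hyperbolic orbifold. Let $T_N$ be the tree dual to the preimage of this family in the universal cover.

The group $G$ acts on $T_N$, and it inverts the edges which correspond to Klein bottles. The stabiliser of an edge $e$ is the group of the corresponding surface. We write $G_e\simeq\Z^2$ for the subgroup which fixes both endpoints. A vertex is called hyperbolic or Seifert according to the corresponding piece.

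If $v$ is a Seifert vertex, let $Z_v=\langle z_v\rangle$ be the normal subgroup of $G_v$ generated by a regular fibre, and let $G_v^+$ be its centraliser in $G_v$, which has index at most $2$. The quotient $G_v/Z_v$ is a free product of cyclic groups and contains a non abelian free group. We have the following two properties.
\begin{itemize}
\item If $e\neq e'$ are adjacent to $v$, then $G_e\cap G_{e'}$ is trivial if $v$ is hyperbolic, and equals $Z_v$ if $v$ is Seifert.
\item If $v,w$ are adjacent Seifert vertices then $Z_v\cap Z_w=1$.
\end{itemize}
The first holds because the peripheral subgroups of a hyperbolic piece, or of the base of a Seifert piece, form a malnormal family. The second holds by minimality, since otherwise the fibration would extend across the surface.

\begin{lemma}\label{Tree}
Let $g\in G$ be non trivial.
\begin{enumerate}
\item If $g\in Z_v$, the fixed set of $g$ is the star of $v$. Thus $v$ is unique, $\langle g\rangle$ has normaliser $G_v$, and $g$ has centraliser $G_v^+$. If $g$ lies in no $Z_v$, it fixes at most one edge. A non cyclic subgroup fixes at most one edge.
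\item Each $G_e$ is its own centraliser. If $G_e$ commutes with $G_{e'}$ then $e=e'$.
\item If the centraliser $C(g)$ contains two elements whose squares do not commute, then $g\in Z_v$ for some $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from the two properties above. The centraliser of $G_e$ preserves $e$, so it lies in a torus or Klein bottle group, in which $G_e$ is its own centraliser. The second point follows.

Suppose $g$ lies in no $Z_v$. If $g$ has no fixed point, $C(g)$ acts faithfully by translations on its axis, so it is cyclic. If the fixed set of $g$ is an edge or the midpoint of an edge, $C(g)$ lies in a torus or Klein bottle group. Otherwise $g$ fixes a single vertex $v$, and $C(g)\leq G_v$. If $v$ is hyperbolic, $C(g)$ is abelian. If $v$ is Seifert, $C(g)$ has cyclic image in $G_v/Z_v$, so $C(g)\cap G_v^+$ is abelian. In every case $C(g)$ has an abelian subgroup of index at most $2$, so its squares commute.
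\end{proof}

For an arbitrary $3$-manifold group $G$, a \emph{hyperbolic vertex group} of $G$ is the stabiliser of a hyperbolic vertex in the tree of a factor of the first kind.

\subsection{Degree}

A morphism between the groups of two aspherical $3$-manifolds is induced by a map, so it has a degree, defined up to sign. We use the following theorem of Wang \cite{Wa} (see also the introduction of \cite{SWWZ}).

\begin{thm}\label{Wang}
Let $M$ be an aspherical $3$-manifold which is not finitely covered by a torus bundle or by the product of a surface and a circle. Then every self-map of $M$ has degree $0$ or $\pm1$.
\end{thm}

\begin{cor}\label{CoHopf}
Let $M$ be of the first kind or modelled on $\SLt$, and let $N$ be aspherical. If $f:\pi_1M\to\pi_1N$ and $f':\pi_1N\to\pi_1M$ have non zero degree, then $f$ is an isomorphism.
\end{cor}

\begin{proof}
By Theorem \ref{Wang} both morphisms have degree $\pm1$, so they are surjective. Since $\pi_1M$ is Hopfian, $f'\circ f$ is injective.
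\end{proof}

\section{Morphisms from hyperbolic pieces}

In this section $\Lambda$ is a torsion-free lattice in $\mathrm{PSL}_2(\mathbb{C})$, not necessarily cocompact. Our aim is the following statement.

\begin{prop}\label{Lattice}
Let $G$ be the group of a $3$-manifold.
\begin{enumerate}
\item There are finitely many embeddings $\Lambda\to G$ up to conjugation. The image of each has finite index in a hyperbolic vertex group of $G$.
\item There is a finite set $E\subset\Lambda\setminus\{1\}$ such that any morphism $\Lambda\to G$ whose kernel avoids $E$ is injective.
\end{enumerate}
\end{prop}

The proof is an application of the method of Bestvina and Paulin \cite{Be,Pa}. Sequences of morphisms to $3$-manifold groups are studied in much greater generality in \cite{GHL}.

We need the fact, which goes back to Morgan and Shalen \cite{MS}, that \emph{every action of $\Lambda$ on an $\R$-tree with abelian arc stabilisers has a fixed point}. To see it, note that the abelian subgroups of $\Lambda$ satisfy the ascending chain condition, so such an action is stable. If it has no fixed point, $\Lambda$ splits over a solvable subgroup by \cite[Theorem 9.5]{BF}. Solvable subgroups of $\Lambda$ are abelian. The splitting would therefore give an essential sphere, disc, annulus or torus in the compact core of $\mathbb{H}^3/\Lambda$, and there is none.

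A sequence of morphisms $f_n:\Lambda\to K$ is \emph{stably injective} if each non trivial element of $\Lambda$ is killed by only finitely many $f_n$.

\begin{lemma}\label{Limit}
Let $f_n:\Lambda\to K$ be stably injective.
\begin{enumerate}
\item If $K$ acts without inversions on a simplicial tree with abelian edge stabilisers, then $f_n(\Lambda)$ fixes a vertex for all large $n$.
\item If $K$ is a torsion-free lattice in $\mathrm{PSL}_2(\mathbb{C})$, the $f_n$ fall into finitely many conjugacy classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the tree or $\mathbb{H}^3$. Fix a finite generating set $S$ of $\Lambda$ and put $\lambda_n=\inf_{x\in X}\max_{s\in S}d(x,f_n(s)x)$. Choose points $x_n$ which realise the infimum up to an error of $1$.

Suppose that $\lambda_n\to\infty$ along a subsequence. An ultralimit of the spaces $(X,x_n,d/\lambda_n)$ is then an $\R$-tree on which $\Lambda$ acts without fixed point. An arc of this tree is a limit of segments $I_n$ whose lengths tend to infinity. If $g$ fixes the arc, $f_n(g)$ acts on the middle of $I_n$ as a translation, exactly in the case of a tree and up to an error which tends to $0$ in the case of $\mathbb{H}^3$.

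Let $c,c'$ be commutators of elements which fix the arc. In the first case $f_n(c)$ and $f_n(c')$ fix a common edge for almost all $n$. In the second they move the midpoint of $I_n$ by less than the Margulis constant. In both cases they commute, so $[c,c']=1$ by stable injectivity. Arc stabilisers are thus solvable, hence abelian, which is a contradiction. So $(\lambda_n)$ is bounded.

In the first case, take an ultralimit of the trees $(X,x_n)$ without rescaling, along any subsequence. It is a simplicial tree with abelian edge stabilisers in $\Lambda$, so $\Lambda$ fixes a vertex. Hence $f_n(\Lambda)$ fixes a vertex for almost all $n$ in the subsequence. As the subsequence is arbitrary, the first point follows.

In the second case, $f_n(\Lambda)$ is non abelian for large $n$. The depth of $x_n$ in an invariant family of disjoint horoballs is then bounded, for otherwise all the $f_n(s)$ would preserve one horoball and commute. After conjugation the $x_n$ lie in a compact set. By discreteness there are finitely many possibilities for the $f_n(s)$.
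\end{proof}

\begin{proof}[Proof of Proposition \ref{Lattice}]
We claim that every stably injective sequence $f_n:\Lambda\to G$ has a subsequence whose terms are all conjugate to one morphism with values in a hyperbolic vertex group.

Apply Lemma \ref{Limit} to the tree of the prime decomposition. If the resulting factor is of the first kind, apply it again to the barycentric subdivision of its tree. After conjugating and passing to a subsequence, all the $f_n$ take values in one group $K$, which is a factor of the second kind or a vertex stabiliser. The group $K$ is not virtually solvable, since $\Lambda$ satisfies no law. So $K$ is either a hyperbolic vertex group, and Lemma \ref{Limit} proves the claim, or the group of a Seifert manifold with hyperbolic base, possibly with boundary.

In the latter case let $\bar f_n:\Lambda\to B$ be the induced morphisms to the group of the base. We may assume that each element of $\Lambda$ is killed either by finitely many or by all but finitely many $\bar f_n$. The elements of the second sort form a normal subgroup. It is abelian since the fibre subgroup is, hence trivial. So $(\bar f_n)$ is stably injective.

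Now $B$ has a finite index subgroup $B_0$ which is free or is the group of a closed orientable surface. We may assume that $\Lambda_0=\bar f_n^{-1}(B_0)$ does not depend on $n$. The group $B_0$ acts on a tree with cyclic edge stabilisers and finitely many orbits of vertices, whose stabilisers are free, and a free group acts freely on a tree. Two applications of Lemma \ref{Limit} to the lattice $\Lambda_0$ show that $\bar f_n(\Lambda_0)=1$ along a subsequence. This is absurd, and the claim follows.

The claim rules out an infinite sequence of pairwise non conjugate embeddings. It also rules out a stably injective sequence of non injective morphisms, which would exist if the second point failed. Applied to a constant sequence, it shows that each embedding has image in a hyperbolic vertex group. This image has finite index, because a discrete subgroup of $\mathrm{PSL}_2(\mathbb{C})$ isomorphic to $\Lambda$ is a lattice.
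\end{proof}

\section{Tight morphisms}

In this section $M$ is irreducible and non geometric, $\Gamma=\pi_1M$, and $G$ is the group of an arbitrary $3$-manifold. Fix a finite presentation of $\Gamma$. A morphism $\Gamma\to G$ is the same thing as a tuple in $G$ which satisfies the relations, so we may speak of a morphism satisfying a formula.

\begin{defi}\label{TightDef}
A morphism $f:\Gamma\to G$ is \emph{tight} if the following conditions hold for the vertices and edges of $T_M$.
\begin{enumerate}
\item[(a)] If $v$ is hyperbolic, $f$ is injective on $\Gamma_v$.
\item[(b)] If $v$ is Seifert, then $f(z_v)\neq1$, and $f(\Gamma_v^+)$ contains two elements whose squares do not commute.
\item[(c)] If $v,w$ are adjacent Seifert vertices, $f(z_v)$ does not centralise $f(\Gamma_w^+)$.
\item[(d)] If $v,w$ are adjacent hyperbolic vertices, no hyperbolic vertex group of $G$ contains both $f(\Gamma_v)$ and $f(\Gamma_w)$.
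\item[(e)] If $e,e'$ are edges in distinct orbits, no conjugate of $f(\Gamma_e)$ commutes with $f(\Gamma_{e'})$.
\end{enumerate}
\end{defi}

\subsection{Expressing tightness}

Condition (d) forbids folding one piece onto its neighbour. Twisting along the torus between the pieces produces infinitely many such foldings, so we quantify over the twists, as is done for factor injectivity in \cite{DBP}.

\begin{prop}\label{Formula}
There is a universal formula $\Phi$, depending on $M$ and $G$, such that
\begin{enumerate}
\item for any group $\Gamma'$, the inclusion $\Gamma\to\Gamma*\Gamma'$ satisfies $\Phi$;
\item any morphism $\Gamma\to G$ which satisfies $\Phi$ is tight.
\end{enumerate}
\end{prop}

\begin{proof}
The conditions are invariant under $\Gamma$, so it is enough to treat finitely many vertices and edges. We take for $\Phi$ the conjunction of the relations of $\Gamma$ and of the conditions below.

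Condition (a) is implied by finitely many inequations, by Proposition \ref{Lattice}. For (b), choose $x,y\in\Gamma_v^+$ with $[x^2,y^2]\neq1$, and require $f(z_v)\neq1$ and $f([x^2,y^2])\neq1$. For (c), choose $y\in\Gamma_w^+$ outside $\Gamma_v$. It does not commute with $z_v$ by Lemma \ref{Tree}, and we require $f([z_v,y])\neq1$. The inclusion satisfies all these inequations. Condition (e) is universal as it stands. The inclusion satisfies it by Lemma \ref{Tree} and malnormality of $\Gamma$.

For (d), let $e$ be an edge with hyperbolic endpoints $v,w$. A \emph{folding} is a pair $(\iota,\iota')$ of embeddings of $\Gamma_v$ and $\Gamma_w$ in the same hyperbolic vertex group of $G$ which agree on $\Gamma_e$. Two foldings are \emph{related} if one is obtained from the other by conjugating $\iota'$ by an element which centralises $\iota(\Gamma_e)$, and then conjugating both embeddings by an element of $G$.

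There are finitely many classes of related foldings. Indeed, $\iota$ and $\iota'$ range over finitely many conjugacy classes by Proposition \ref{Lattice}. Moreover, two conjugate embeddings of $\Gamma_w$ which agree with $\iota$ on $\Gamma_e$ are conjugate by an element centralising $\iota(\Gamma_e)$.

Choose a folding $(\iota,\iota')$ in each class. The two images have finite index in the same lattice, so their intersection is non abelian. Hence we can pick $x\in\Gamma_v\setminus\Gamma_e$ and $y\in\Gamma_w$ with $\iota(x)=\iota'(y)$. For each of these finitely many pairs $(x,y)$ we require
\begin{equation}\label{NoFold}
\forall t\quad \big(\,t\text{ centralises }f(\Gamma_e)\ \Longrightarrow\ f(x)\neq tf(y)t^{-1}\big).
\end{equation}
If $f$ satisfies (a) but violates (d) at $e$, its restrictions form a folding. This folding is related to a chosen one, so the corresponding instance of \eqref{NoFold} fails. On the other hand the inclusion satisfies \eqref{NoFold}. Indeed, $t$ then lies in $\Gamma_e$, so $tyt^{-1}\in\Gamma_w$, whereas $x\notin\Gamma_w$ since $\Gamma_v\cap\Gamma_w=\Gamma_e$.
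\end{proof}

\subsection{The degree of a tight morphism}

\begin{prop}\label{Degree}
Let $f:\Gamma\to G$ be tight. Then $f(\Gamma)$ lies in a factor $K=\pi_1N$ of $G$. If $K$ is of the first kind, then $N$ is non geometric and $f:\Gamma\to K$ has non zero degree. Moreover, in this case each edge group of $T_N$ contains a $K$-conjugate of $f(\Gamma_e)$ for some edge $e$ of $T_M$.
\end{prop}

\begin{proof}
\textbf{Step 1: the image lies in a factor.} If $v$ is hyperbolic, $f(\Gamma_v)$ lies in a factor by Proposition \ref{Lattice}. If $v$ is Seifert, $f(z_v)$ has non abelian centraliser, so it lies in a factor. This factor contains $f(\Gamma_v)$, which normalises $\langle f(z_v)\rangle$. By (a) and (b), the images of adjacent vertex groups intersect non trivially. Hence a single factor $K$ contains all the $f(\Gamma_v)$. It is normalised by $f(\Gamma)$, so it contains $f(\Gamma)$.

From now on $K$ is of the first kind.

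\medskip\noindent\textbf{Step 2: a map between the trees.} If $v$ is hyperbolic, $f(\Gamma_v)$ fixes a hyperbolic vertex $v'$ of $T_N$, which is unique since $f(\Gamma_v)$ is non abelian. If $v$ is Seifert, then by (b) and Lemma \ref{Tree} we have $f(z_v)\in Z_{v'}$ for a unique Seifert vertex $v'$, and $f(\Gamma_v)$ fixes $v'$. The map $v\mapsto v'$ is equivariant.

Let $e$ be an edge with endpoints $v,w$. We claim that $v'\neq w'$. This is clear if $v$ and $w$ have different types, and it follows from (d) if both are hyperbolic. If both are Seifert and $v'=w'$, then $f(z_v)$ and $f(z_w)$ have the same centraliser. This centraliser contains $f(\Gamma_w^+)$, contradicting (c).

Next, $f$ is injective on $\Gamma_e$. This follows from (a) if an endpoint is hyperbolic. Otherwise $z_v$ and $z_w$ generate a finite index subgroup of $\Gamma_e$, and $f$ is injective on this subgroup because $Z_{v'}\cap Z_{w'}=1$.

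The non cyclic group $f(\Gamma_e)$ fixes the segment $[v',w']$, so this segment is an edge $e'$. In particular $N$ is non geometric. Since edge groups are abelian, (e) shows that edges in distinct $\Gamma$-orbits are sent to edges in distinct $K$-orbits.

\medskip\noindent\textbf{Step 3: computing the degree.} Let $S\subset M$ and $S'\subset N$ be the surfaces corresponding to $e$ and $e'$. Let $U_S$ and $U_{S'}$ be closed regular neighbourhoods, which are orientable interval bundles. The group $\pi_1S$ is torsion-free and contains $\Gamma_e$ with index at most $2$, so $f$ embeds it in $\pi_1S'$. An element swaps the endpoints of $e$ if and only if its image swaps those of $e'$. Any embedding between torus or Klein bottle groups is induced by a finite covering, so $f|_{\pi_1S}$ is induced by a finite covering of interval bundles $U_S\to U_{S'}$. Composing with the fibrewise reflection if necessary, we may assume that its lift sends the side of $v$ to the side of $v'$.

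These coverings define an equivariant map on the preimage of $\bigcup U_S$ in the universal cover of $M$. In each universal cover, the closures of the components of the complement of the neighbourhoods are contractible and are indexed by the vertices of the tree. We can therefore extend the map equivariantly, sending the component of $v$ into the component of $v'$.

We obtain a map $M\to N$ which induces $f$. Under this map, the preimage of the interior of $U_{S'}$ is the union of the interiors of those $U_S$ which are sent to it. By Step 2 there is at most one. If there is one, the degree of $f$ is, up to sign, the number of sheets of the connected covering $U_S\to U_{S'}$. If there is none, the degree is zero. The first case occurs for at least one $S'$. So the degree is non zero, and the first case occurs for every $S'$.
\end{proof}

\section{First obstruction to rigidity: sphere bundle summands}

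We now show that the only summands which can escape first-order logic are the copies of $S^1\times S^2$. In this section $M$ and $N$ are arbitrary $3$-manifolds.

\begin{lemma}\label{Definable}
There are formulas $\alpha(x,y)$ and $\delta(y)$ such that, for $G=\pi_1M$ and for $G=\pi_1N$, the sets $\{x\mid G\models\alpha(x,g)\}$ with $G\models\delta(g)$ are exactly the factors of $G$ of the second kind.
\end{lemma}

\begin{proof}
Let $D$ be a common multiple of the orders of the finite factors of both groups. Suppose $g\neq1$ and $g^D=1$. If $g$, $x$ and $gx$ all have finite order, they have a common fixed point in the tree of the prime decomposition. So $\{x\mid x^D=(gx)^D=1\}$ is the factor which contains $g$. This accounts for the finite factors.

If $g^D\neq1$, put $A(g)=\{x\mid [xgx^{-1},g]=1\}$. Call $g$ \emph{good} if
\begin{enumerate}
\item[(i)] $A(g)$ is a malnormal subgroup with no non trivial element of order dividing $D$;
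\item[(ii)] $A(g)$ is non abelian, or its subgroup of squares has index greater than $2$;
\item[(iii)] $A(g)$ contains the image of no cusp subgroup under an embedding $\Lambda\to G$, where $\Lambda$ ranges over the groups of the hyperbolic pieces of the summands of $M$ and $N$.
\end{enumerate}
By Proposition \ref{Lattice}, applied to both groups, one formula expresses this in both. It remains to show that the groups $A(g)$ with $g$ good are exactly the infinite factors of the second kind.

Let $K$ be such a factor, and let $g\neq1$ lie in an abelian normal subgroup of $K$. Then $A(g)=K$ by malnormality of $K$. Conditions (i) and (ii) are clear, and (iii) follows from Proposition \ref{Lattice}.

Conversely, let $g$ be good and put $A=A(g)$. Then $A$ is torsion-free and non cyclic, and it contains the normaliser of each of its non trivial subgroups. If $g$ lay in no factor, $A$ would act faithfully on the axis of $g$ and would be cyclic. So $g$ lies in an infinite factor $K$, and $A\leq K$.

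If $K$ is Seifert, $g^2$ centralises the fibre subgroup. So $A$ contains this subgroup, and $A=K$. If $K$ is a Sol group, $A$ does not embed in $\Z$ or $\Z/2*\Z/2$. So it meets the normal subgroup $\Z^2$, hence contains it, and again $A=K$.

Suppose finally that $K$ is of the first kind, and consider its tree. If $g$ had no fixed point, $A$ would be cyclic as above. So $g$ has a non empty fixed set, of diameter at most $2$. For $x\in A$ this set meets its translate by $x$, since commuting elliptic isometries have a common fixed point. Hence $A$ has bounded orbits.

Assume $g^2$ fixes a Seifert vertex $v$. Then $z_v$ commutes with $g^4$, so $A$ contains $Z_v$, and hence $K_v$. By (iii), each neighbour $w$ of $v$ is Seifert. As $Z_w\leq K_v$, the group $A$ contains $K_w$ too. By induction $A$ contains all the vertex groups, so its orbits are unbounded, a contradiction.

Thus $g^2$ fixes only hyperbolic vertices. It fixes no edge, since $A$ would then contain a cusp subgroup. So it fixes a single vertex $v$, and it is a loxodromic element of the lattice $K_v$. Then $A$ fixes $v$ and preserves the axis of $g^2$ in $\mathbb{H}^3$, so $A$ is cyclic. This last contradiction ends the proof.
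\end{proof}

\begin{prop}\label{Summands}
If $\pi_1M\equiv\pi_1N$, there is a bijection between the irreducible summands of $M$ and those of $N$ which preserves the kind. Corresponding summands of the first kind are homeomorphic, and corresponding summands of the second kind have elementarily equivalent groups.
\end{prop}

\begin{proof}
By Lemma \ref{Definable}, for any sentence $\sigma$ and any integer $r$ there is a sentence which says, in both groups, that exactly $r$ conjugacy classes of factors of the second kind satisfy $\sigma$. The finitely many theories involved can be separated by sentences. This gives the bijection for the second kind.

Let $M_1,\dots,M_p$ and $N_1,\dots,N_q$ be the summands of the first kind, and put $G=\pi_1N$. Suppose $M_i$ and $M_j$ are hyperbolic with $i\neq j$. Take one pair of embeddings $\iota:\pi_1M_i\to G$ and $\iota':\pi_1M_j\to G$ with images in the same factor for each pair of conjugacy classes in which this is possible. The images have finite index in that factor, so we can choose non trivial $x,y$ with $\iota(x)=\iota'(y)$. By Proposition \ref{Lattice}, this gives a finite set $L_{ij}$ of pairs $(x,y)$.

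Consider the sentence which asserts that there exist morphisms $f_i$ from $\pi_1M_i$ to the ambient group such that:
\begin{itemize}
\item if $M_i$ is hyperbolic, $f_i$ kills no element of the set $E$ given by Proposition \ref{Lattice} for $G$;
\item if $M_i$ is non geometric, $f_i$ satisfies the formula $\Phi$ given by Proposition \ref{Formula} for $G$, and its image lies in no factor of the second kind;
\item if $M_i,M_j$ are hyperbolic, $i\neq j$ and $(x,y)\in L_{ij}$, then $f_i(x)$ is not conjugate to $f_j(y)$;
\item if $M_i,M_j$ are non geometric and $i\neq j$, no conjugate of the image under $f_i$ of an edge group commutes with the image under $f_j$ of an edge group.
\end{itemize}
The inclusions of the factors show that this sentence holds in $\pi_1M$. So it holds in $G$.

By Propositions \ref{Lattice} and \ref{Degree}, each $f_i$ is conjugate to a morphism $\pi_1M_i\to\pi_1N_{s(i)}$ of non zero degree, and $N_{s(i)}$ is hyperbolic if and only if $M_i$ is. The map $s$ is injective. For hyperbolic summands this follows from the third condition. For the others it follows from the fourth condition and the last assertion of Proposition \ref{Degree}.

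By symmetry there is a similar injection $s'$ in the other direction. So $p=q$, and $s'\circ s$ is a permutation. Composing the morphisms along the cycle through $i$ gives a morphism $\pi_1N_{s(i)}\to\pi_1M_i$ of non zero degree. By Corollary \ref{CoHopf}, $M_i$ and $N_{s(i)}$ have isomorphic groups, so they are homeomorphic.
\end{proof}

\section{Second obstruction to rigidity: rescaling the fibre}

In this section and the next, $M$ and $N$ are Seifert fibred over hyperbolic orbifolds. Write $\Gamma=\pi_1M$ as an extension
$$1\to\langle z\rangle\to\Gamma\to B\to1.$$
The group $B$ of the base acts on $\langle z\rangle$ through its orientation character $w$. Let $\xi\in H^2(B;\Z^w)$ be the class of the extension. We use primes for the corresponding objects of $N$.

The subgroup $\langle z\rangle$ is the set of elements which commute with all squares, since a finite index subgroup of $B$ has trivial centraliser. So statements about the fibre and about $B$ are first-order statements about $\Gamma$, by a translation which does not depend on $M$.

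Let $C_1,\dots,C_k$ be the cone subgroups of $B$, of orders $\alpha_1,\dots,\alpha_k$. We recall the theory of Seifert invariants \cite{Sc} in cohomological form. The restriction map
$$H^2(B;\Z^w)\to\bigoplus_i H^2(C_i;\Z)=\bigoplus_i\Z/\alpha_i$$
is onto. The Euler number $e:H^2(B;\Z^w)\to H^2(B;\Q^w)\simeq\Q$ is injective on its kernel. With suitable choices of generators, a class with restrictions $(\beta_i)$ has Euler number congruent to $\sum\beta_i/\alpha_i$ modulo $\Z$. The geometry of $M$ is $\SLt$ if $e(\xi)\neq0$, and $\HR$ otherwise.

\subsection{Fibred morphisms}

A morphism $f:\Gamma\to\Gamma'$ is \emph{fibred} if $f(z)=z'^{\kappa}$ for some $\kappa\neq0$. This is a universal condition, and the identity satisfies it. A fibred morphism induces $\bar f:B\to B'$ with
\begin{equation}\label{Euler}
w'\circ\bar f=w,\qquad \bar f^*\xi'=\kappa\,\xi .
\end{equation}
Say that $\bar f$ has non zero degree if $\bar f^*:H^2(B';\Q^{w'})\to H^2(B;\Q^w)$ is non zero. The spectral sequence of the extension gives a natural isomorphism $H^3(\Gamma;\Q)\simeq H^2(B;H^1(\langle z\rangle;\Q))$. So $f$ has non zero degree if and only if $\bar f$ does.

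\begin{prop}\label{SL}
Suppose $M$ is modelled on $\SLt$. Then any fibred morphism $\Gamma\to\Gamma'$ has non zero degree. If $\Gamma\equiv\Gamma'$, then $M$ and $N$ are homeomorphic.
\end{prop}

\begin{proof}
By \eqref{Euler}, $e(\bar f^*\xi')\neq0$. So $\bar f$ has non zero degree, and $e(\xi')\neq0$. If $\Gamma\equiv\Gamma'$ there are fibred morphisms in both directions. Both have non zero degree, and Corollary \ref{CoHopf} applies.
\end{proof}

\begin{lemma}\label{Kneser}
Let $f$ be fibred. Suppose that $\bar f$ has non zero degree and is injective on finite subgroups. Then $|\chi(B)|\geq|\chi(B')|$, and equality implies that $\bar f$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $S'\leq\ker w'$ be a torsion-free normal subgroup of finite index in $B'$, and put $S=\bar f^{-1}(S')$. Both are groups of closed orientable surfaces, and $[B:S]\leq[B':S']$. Restriction to a finite index subgroup is injective in rational cohomology, so $S\to S'$ has degree $d\neq0$. Kneser's inequality $|\chi(S)|\geq|d|\,|\chi(S')|$ reads
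$$[B:S]\,|\chi(B)|\geq|d|\,[B':S']\,|\chi(B')|.$$
This gives the inequality. In case of equality the indices agree, $|d|=1$, and the two surfaces have the same genus. So $S\to S'$ is onto, hence an isomorphism, and $B/S\to B'/S'$ is an isomorphism too.
\end{proof}

\subsection{Manifolds with singular fibres}

\begin{defi}
Suppose $M$ and $N$ are modelled on $\HR$. We say that $N$ is a \emph{rescaling} of $M$ if there is an isomorphism $B\simeq B'$, respecting the orientation characters, under which $\xi'=\kappa\xi$ for an integer $\kappa$ prime to all the $\alpha_i$.
\end{defi}

In other words, the invariants $\beta_i\in\Z/\alpha_i$ are all multiplied by $\kappa$. In particular a manifold has finitely many rescalings.

\begin{prop}\label{Rescaling}
Suppose $M$ and $N$ are modelled on $\HR$ and both have singular fibres. Then $\Gamma\equiv\Gamma'$ if and only if $N$ is a rescaling of $M$.
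\end{prop}

\begin{proof}
Suppose $\Gamma\equiv\Gamma'$. Consider the sentence which asserts the existence of a fibred morphism $f$ from $\Gamma$ such that
\begin{itemize}
\item $f(z)$ is not a $p$-th power in the fibre subgroup, for any prime $p$ dividing some $\alpha_i$;
\item $\bar f$ is injective on each $C_i$;
\item for $i\neq j$, no conjugate of $\bar f(C_i)$ commutes with $\bar f(C_j)$.
\end{itemize}
The identity satisfies these conditions, since $C_i$ is the centraliser in $B$ of each of its non trivial elements. So there is such a morphism $f:\Gamma\to\Gamma'$.

The group $\bar f(C_1)$ is conjugate into a cone subgroup of $B'$, say $C_1'$, and no other $\bar f(C_j)$ is conjugate into $C'_1$. Take $\eta\in H^2(B';\Z^{w'})$ which restricts to a generator of $H^2(C'_1;\Z)$, and to zero on the other cone subgroups. Then $\bar f^*\eta$ restricts non trivially to $C_1$ and trivially to the other $C_j$. Its Euler number is therefore not an integer, so $\bar f$ has non zero degree.

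By Lemma \ref{Kneser} and symmetry, $\chi(B)=\chi(B')$ and $\bar f$ is an isomorphism. By \eqref{Euler} and the first condition, $N$ is a rescaling of $M$.

For the converse, let $m$ be the least common multiple of the $\alpha_i$. The class $m\xi$ has trivial restrictions and Euler number zero, so it vanishes. Hence $\xi$ is the image under the Bockstein map of a crossed homomorphism $\rho:B\to(\Z/m)^w$. This means that $\Gamma$ is isomorphic to
$$\Gamma_\rho=\{(x,b)\in\Z\rtimes_wB\mid x\equiv\rho(b)\bmod m\},$$
and likewise $\Gamma'\simeq\Gamma_{\kappa\rho}$.

A non principal ultrapower $\Z^*$ of $\Z$ over $\mathbb{N}$ is the direct sum of $\widehat\Z$ and a divisible group. Multiplying the first summand by a unit congruent to $\kappa$ modulo $m$, we get an automorphism $\theta$ of $\Z^*$ which acts as $\kappa$ on $\Z^*/m\Z^*=\Z/m$. The map $(x,b)\mapsto(\theta(x),b)$ is then an isomorphism between the ultrapowers of $\Gamma_\rho$ and $\Gamma_{\kappa\rho}$. So $\Gamma\equiv\Gamma'$.
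\end{proof}

For an orientable base, the converse direction is essentially known. In that case $\Gamma\times\Z\simeq\Gamma'\times\Z$ (see \cite{He}), and this implies elementary equivalence by a theorem of Oger \cite{Og83}.

\section{Third obstruction to rigidity: the genus of the base}

If $M$ is modelled on $\HR$ and has no singular fibres, then $\xi=0$ and $\Gamma=\Z\rtimes_wB$. If the base is orientable, $M$ is a \emph{product}. Otherwise the base is a connected sum of $g\geq3$ projective planes, and we call $M$ the \emph{twisted product of genus $g$}.

\begin{prop}\label{Products}
Let $M$ and $N$ be products or twisted products.
\begin{enumerate}
\item If $M$ is a product, then $\Gamma\equiv\Gamma'$ if and only if $N$ is a product.
\item If $M$ is a twisted product of odd genus and $\Gamma\equiv\Gamma'$, then $N$ is homeomorphic to $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Products are the manifolds in this family whose group has non trivial centre. The groups of closed orientable surfaces of genus at least $2$ are elementarily equivalent \cite{Se6,KM}, and elementary equivalence is preserved by direct products. This proves the first point.

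For the second, view $w$ as a class in $H^1(B;\Z/2)$. Its square is non zero if and only if the genus is odd. Since $\Gamma\equiv\Gamma'$, there is a fibred morphism $f:\Gamma\to\Gamma'$, and $\bar f^*(w'^2)=w^2\neq0$. So $N$ has odd genus, and $\bar f^*$ is non zero on $H^2(B';\Z/2)$. This group is the reduction modulo $2$ of $H^2(B';\Z^{w'})\simeq\Z$, so $\bar f$ has non zero degree. By Lemma \ref{Kneser} and symmetry, the two genera are equal.
\end{proof}

\section{Characterisation of elementary equivalence}

We can now assemble the results, starting with the aspherical case.

\begin{thm}\label{MainAspherical}
Let $M$ and $N$ be closed orientable aspherical $3$-manifolds. If $\pi_1M\equiv\pi_1N$, then one of the following holds:
\begin{enumerate}
\item $M$ and $N$ are homeomorphic;
\item both are modelled on $\HR$ and have singular fibres, and $N$ is a rescaling of $M$;
\item both are products of a circle with a surface of genus at least $2$;
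\item both are twisted products of even genus.
\end{enumerate}
Conversely, each of the first three conditions implies $\pi_1M\equiv\pi_1N$. In particular, $M$ is rigid if it is not modelled on $\HR$.
\end{thm}

\begin{proof}
The converse follows from Propositions \ref{Rescaling} and \ref{Products}. Suppose $\pi_1M\equiv\pi_1N$. By Proposition \ref{Summands} the manifolds are of the same kind, and they are homeomorphic if this is the first kind. So assume both are of the second kind.

Lasserre \cite{La} proved that a polycyclic-by-finite group is determined by its theory among finitely generated groups, provided that in each finite index subgroup $H$, every central element has a non zero power in $[H,H]$. This condition holds for Sol manifolds, where all these centres are trivial. It holds for Nil manifolds, where the centre of $H$ lies in the centre of its Fitting subgroup, which is commensurable with the derived subgroup of the Fitting subgroup. So we may assume that neither manifold is modelled on Nil or Sol.

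If one manifold is flat, both groups satisfy a law, so both manifolds are flat. Elementarily equivalent finitely generated virtually abelian groups have the same finite quotients \cite{Og88}, hence the same abelianisation. The six orientable flat $3$-manifolds have first homology groups
$$\Z^3,\quad \Z\oplus(\Z/2)^2,\quad \Z\oplus\Z/3,\quad \Z\oplus\Z/2,\quad \Z,\quad (\Z/4)^2,$$
so $M$ and $N$ are homeomorphic.

In the remaining case both manifolds are Seifert fibred over hyperbolic orbifolds. By Proposition \ref{SL} we may assume that both are modelled on $\HR$. The groups of the bases are elementarily equivalent, so one has torsion if and only if the other does. We conclude by Proposition \ref{Rescaling} if there are singular fibres, and by Proposition \ref{Products} if there are none.
\end{proof}

We turn to connected sums. For the converse direction below, and only there, we use two theorems from Sela's preprint \cite[Section 7]{Se10}. First, if $A\equiv A'$ and $B\equiv B'$ then $A*B\equiv A'*B'$. Second, if $A$ and $B$ are non trivial and not both of order $2$, then $A*B\equiv A*B*F$ for every finitely generated free group $F$.

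\begin{thm}\label{MainGeneral}
Let $M$ and $N$ be closed orientable $3$-manifolds. If $\pi_1M\equiv\pi_1N$, there is a bijection between their irreducible summands such that corresponding summands either are spherical with isomorphic groups, or are aspherical with elementarily equivalent groups, and hence as in Theorem \ref{MainAspherical}.

Conversely, suppose that such a bijection exists, and that both groups are non trivial free products other than $\Z/2*\Z/2$. Then $\pi_1M\equiv\pi_1N$.
\end{thm}

\begin{proof}
The first assertion is Proposition \ref{Summands}, since a finite group is determined by its theory. For the converse, Sela's second theorem allows us to add copies of $S^1\times S^2$ until both manifolds have the same number of them. His first theorem then applies to one summand at a time.
\end{proof}

\begin{rmk}
Let $M\neq S^3$ be irreducible, and let $N$ be its connected sum with at least one copy of $S^1\times S^2$. If $M$ is of the second kind then $\pi_1M\not\equiv\pi_1N$, because by Lemma \ref{Definable} one can say that the whole group is a factor of the second kind. If $M$ is hyperbolic then $\pi_1M\equiv\pi_1N$ by \cite{Se7}. If $M$ is non geometric, the two groups satisfy the same $\forall\exists$-sentences by \cite{AF}, but our method does not decide whether they are elementarily equivalent. Nor does it decide the converse in the fourth case of Theorem \ref{MainAspherical}.
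\end{rmk}

Finally, the formulas which compare two manifolds can also be applied to a single one. The hyperbolic analogue of the next statement follows from \cite{OH}.

\begin{thm}\label{MainHomogeneous}
Let $M$ be a closed orientable irreducible $3$-manifold which is non geometric or modelled on $\SLt$, and let $\Gamma=\pi_1M$. Then the orbit of any finite tuple under $\mathrm{Aut}(\Gamma)$ is definable without parameters. In particular $\Gamma$ is homogeneous, and it embeds elementarily in every group elementarily equivalent to it.
\end{thm}

\begin{proof}
Let $\bar a$ be the generating tuple of a finite presentation of $\Gamma$. If $M$ is non geometric, let $\Phi$ be the formula of Proposition \ref{Formula} for $G=\Gamma$. Otherwise let $\Phi$ be the formula which defines fibred morphisms. The tuple $\bar a$ satisfies $\Phi$. Any other solution defines an endomorphism of non zero degree, by Proposition \ref{Degree} or \ref{SL}, and this is an automorphism by Corollary \ref{CoHopf}. So $\Phi$ defines the orbit of $\bar a$.

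Any finite tuple can be written as a tuple of words $\bar u(\bar a)$, and its orbit is defined by $\exists\bar x\,(\Phi(\bar x)\wedge\bar y=\bar u(\bar x))$. Hence $\Gamma$ is homogeneous and atomic, and a countable atomic model is prime.
\end{proof}

\end{document}
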